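\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corAone}{Corollary A.1}
\newtheorem*{corAtwo}{Corollary A.2}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bP{\mathbb P}
\newcommand\cC{\mathcal C}
\newcommand\Qbar{\overline{\bQ}}
\newcommand\kbar{\overline{k}}
\newcommand\fq{\mathfrak q}
\newcommand\fr{\mathfrak r}
\newcommand\bq{\overline{\mathfrak q}}
\newcommand\br{\overline{\mathfrak r}}
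\newcommand\Nm{\mathfrak N}
\newcommand\ab{\mathrm{ab}}
\DeclareMathOperator\Iso{Iso}
\DeclareMathOperator\OutIso{OutIso}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Spec{Spec}

\title{The pro-$p$ anabelian geometry of function fields\\ and curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ and $E$ be finitely generated fields of characteristic zero, and $\Omega/E$ a Galois extension which contains $\mu_p$ and has no cyclic extension of degree $p$, for one prime number $p$. We prove that every open homomorphism $G_F\to G(\Omega/E)$ which does not factor through the Galois group of the field of constants of $F$ is induced by a unique field embedding. In particular, the Hom-form of Grothendieck's birational anabelian conjecture holds for nonconstant homomorphisms of maximal pro-$2$ Galois groups. We prove the corresponding statement for hyperbolic curves over number fields. No compatibility with the Galois group of a base field is assumed, and the results are unconditional. As a by-product, we extend Shimizu's relative pro-$\cC$ Neukirch--Uchida theorem to homomorphisms and to totally real fields.
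\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

By the theorems of Neukirch, Uchida and Pop (cf.\ \cite{NSW,Pop}), a finitely generated field of characteristic zero is determined by its absolute Galois group. One expects more in two directions. Small quotients of the Galois group should suffice, and open homomorphisms, as well as isomorphisms, should come from maps of fields.

For number fields, Shimizu \cite{Shimizu} treated isomorphisms of maximal pro-$\cC$ quotients when the set $\Sigma(\cC)$ of primes occurring in $\cC$ has positive upper density. He has since reached a single prime $p$, for $p=2$ or fields with a complex prime, assuming the weak $p$-adic Schanuel conjecture \cite{Shimizu2}. That paper also reports an announced proof of this conjecture, and announces an unconditional result for number fields containing $\mu_p$. In the other direction, Uchida's conjecture \cite{Uchida} on open homomorphisms was proved in \cite{OpenAI}, following work of Hoshi \cite{Hoshi}; see also \cite{Mao}. These results on homomorphisms use Galois groups in which all primes occur.

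For curves and function fields, Mochizuki \cite{Mochizuki} and Corry--Pop \cite{Corry-Pop} proved \emph{relative} pro-$p$ theorems for homomorphisms. There only the geometric part of the group is made pro-$p$. The whole absolute Galois group of a common base field is retained, and homomorphisms must induce the identity on it.

In this paper we go in both directions at once, with no base field fixed. Call a field \emph{$p$-closed} if it has no cyclic extension of degree $p$. Let $F$ be a finitely generated field (always of characteristic zero) with field of constants $k=F\cap\Qbar$. Call a homomorphism defined on $G_F$ \emph{constant} if it factors through $G_k$. Our main result is the following.

\begin{thmA}[Theorem \ref{main}]
Let $F,E$ be finitely generated fields, $p$ a prime number, and $\Omega/E$ a Galois extension such that $\Omega$ is $p$-closed and contains $\mu_p$. Let
\[
\sigma:G_F\longrightarrow G(\Omega/E)
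\]
be a nonconstant open homomorphism. Then there is a unique field embedding $\tau:\Omega\to\overline F$ such that $g\circ\tau=\tau\circ\sigma(g)$ for all $g\in G_F$.
\end{thmA}

It follows that $\tau(E)\subset F$. If $\sigma$ factors through a quotient $G(\Omega'/F)$, then also $\tau(\Omega)\subset\Omega'$. Thus Theorem A applies to homomorphisms $G_F^{(2)}\to G_E^{(2)}$ of maximal pro-$2$ quotients for all $F,E$, and to homomorphisms $G_F^{(p)}\to G_E^{(p)}$ whenever $\mu_p\subset E$.

\begin{corAone}[Corollary \ref{isom}]
For $i=1,2$, let $F_i$ be a finitely generated field and $\Omega_i/F_i$ a Galois extension which is $p_i$-closed and contains $\mu_{p_i}$ for some prime $p_i$. Assume that $F_1,F_2$ are not both number fields. Then the canonical map
\[
\Iso(\Omega_2/F_2,\Omega_1/F_1)\longrightarrow\Iso(G(\Omega_1/F_1),G(\Omega_2/F_2))
\]
is bijective.
\end{corAone}

\begin{corAtwo}[Corollary \ref{outer}]
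Let $\cC$ be a full class of finite groups containing $\bZ/2\bZ$. For $F_1,F_2$ as above, the canonical map $\Iso(F_2,F_1)\to\OutIso(G_{F_1}^{\cC},G_{F_2}^{\cC})$ is bijective.
\end{corAtwo}

For example, for $n\geq1$ the outer automorphism group of the pro-$2$ group $G^{(2)}_{\bQ(x_1,\dots,x_n)}$ is the Cremona group of $\bP^n_\bQ$.

Our second result concerns curves. Let $Y$ be a hyperbolic curve over a number field $K$, and $\Delta_Y$ its pro-$p$ geometric fundamental group. Let $\Omega/K$ be a $p$-closed Galois extension containing $\mu_p$ such that $G_\Omega$ acts trivially on $H^1(Y_{\overline K},\bF_p)$. Then $\pi_1(Y)$ has a natural quotient $\Pi_Y^\Omega$, which is an extension of $G(\Omega/K)$ by $\Delta_Y$ (Definition \ref{adapted}). When $\Omega=K^{(p)}$, it is the maximal pro-$p$ quotient of the arithmetic fundamental group.

\begin{thmB}[Theorem \ref{curves}]
Let $X$ be a smooth geometrically connected variety over a number field $k$. Then the dominant morphisms of schemes $X\to Y$ correspond bijectively to the conjugacy classes of open homomorphisms $\pi_1(X)\to\Pi_Y^\Omega$ which do not factor through $G_k$.
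\end{thmB}

Isomorphisms of such groups were studied in \cite{Mochizuki2} for solvably closed $\Omega$. Constant homomorphisms must be excluded in Theorem B (Remark \ref{limits}).

On the way we obtain a relative theorem for number fields, which needs neither roots of unity nor a complex prime.

\begin{thmC}[Theorem \ref{relative}]
Let $k,K$ be number fields and $\Omega/K$ a $p$-closed Galois extension. Every homomorphism $G_k\to G(\Omega/K)$ which commutes with the restriction maps to $G_\bQ^{\ab}/p$ is induced by a unique embedding $\Omega\to\kbar$.
\end{thmC}

This contains \cite[Theorem B]{Shimizu} and removes its hypothesis that $2\in\Sigma(\cC)$ or that one of the fields has a complex prime. Apart from Theorem C, we do not classify constant homomorphisms. In particular, we do not settle the absolute pro-$p$ problem for number fields themselves.

We now explain the method. In \S1, following Uchida \cite{Uchida}, we link primes $\fr$ of $k$ to primes $\fq$ of $K$ by means of a homomorphism $G_k\to G_K^{(p)}$. The Frobenius element at $\fr$ goes to the $u$-th power of the one at $\fq$, where $u\in\bZ_p$ and $\Nm(\fr)=\Nm(\fq)^u$. With only one prime $p$ available, this equation alone does not compare the residue characteristics. It does so once $u$ is known to be rational. In \S2 we show that the homomorphism then comes from a field embedding. The argument is a variant of those in \cite[\S5]{Shimizu} and \cite{Hoshi}, arranged so that one linked pair above each rational prime suffices.

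The new step is the rationality of $u$, proved in \S\S3--4. In the situation of Theorem B, the Jacobians of the $p$-coverings of $Y$ contribute to the homology of coverings of $X$. Hence $\lambda^u$ is algebraic for each of their Frobenius eigenvalues $\lambda$ at $\fq$. We show that these eigenvalues generate a group of infinite rank (Proposition \ref{rank}). The classical six exponentials theorem then gives $u\in\bQ$. Other forms of $p$-adic transcendence theory are applied to logarithms of elements of number fields in \cite{Shimizu2}. Here the algebraic numbers come from the geometry, and Schanuel's conjecture is not needed.

Theorem B now follows from Mochizuki's theorem. For Theorem A we pass from curves to fields by Kummer theory, as in \cite{Corry-Pop}. There is an extra difficulty: we do not know in advance that $\sigma$ is open on the geometric parts. In \S5 we isolate a class of functions to which the result for curves does apply, and recover the field structure from this class. The main results are proved in \S6.

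\section*{Notation}
\begin{itemize}
\item We fix a prime number $p$. Homomorphisms of profinite groups are continuous, and \emph{open} means having open image. We write $G^{(p)}$ for the maximal pro-$p$ quotient of $G$. ``Almost all'' means all but finitely many.

\item For a field $E$, we write $G_E$ for its absolute Galois group, $E^{(p)}$ for its maximal pro-$p$ extension, and $G(\Omega/E)$ for the Galois group of $\Omega/E$. For a full class $\cC$, we define $E^\cC$ and $G_E^\cC$ likewise. The set $\Iso(\Omega_2/F_2,\Omega_1/F_1)$ consists of the isomorphisms $\Omega_2\to\Omega_1$ carrying $F_2$ onto $F_1$, and $\OutIso$ denotes isomorphisms modulo conjugation.

\item For a finitely generated field $F$ with field of constants $k$, we put $N_F=\Ker(G_F\to G_k)$. If $F'/F$ is finite, then $N_{F'}=N_F\cap G_{F'}$.

\item A $p$-closed field $\Omega$ contains $L^{(p)}$ for each subfield $L$, and $\Omega\cap\Qbar$ is $p$-closed. If $\mu_p\subset\Omega$, then $\Omega^*$ is $p$-divisible.

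\item An embedding $\tau:\Omega\to\overline F$ \emph{induces} $\sigma:G_F\to G(\Omega/E)$ if $g\tau=\tau\sigma(g)$ for all $g\in G_F$. We call $\sigma$ \emph{geometric} if such a $\tau$ exists.

\item Primes are nonarchimedean. We write $\bq,\br$ for primes of infinite extensions, and $\fq,\fr$ for their restrictions to the base number field. We write $\Nm$ for the absolute norm, and $D_{\bq}\supset I_{\bq}$ for the decomposition and inertia groups. Frobenius elements are arithmetic.
\end{itemize}

\section{The local correspondence for homomorphisms}

Let $k,K$ be number fields and $\sigma:G_k\to G_K^{(p)}$ a homomorphism. We use three known facts.
\begin{itemize}
\item[(a)] The decomposition group $D_{\bq}\subset G_K^{(p)}$ is $G_{K_\fq}^{(p)}$ \cite[Proposition 1.2]{Shimizu}. Suppose $\fq\nmid p$. Then $D_{\bq}/I_{\bq}\simeq\bZ_p$. If $\mu_p\not\subset K_\fq$, then $I_{\bq}=1$. Otherwise $I_{\bq}\simeq\bZ_p$, and Frobenius acts on it by $\Nm(\fq)$.
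\item[(b)] A closed subgroup of $G_K^{(p)}$ of the form $\bZ_p\rtimes\bZ_p$, with faithful action, lies in $D_{\bq}$ for some $\bq\nmid p$ \cite[Proposition 2.10]{Shimizu}.
\item[(c)] If $p$ is odd or $K$ is totally imaginary, then $G_K^{(p)}$ has cohomological dimension at most $2$ \cite[(8.3.18), (10.4.8)]{NSW}. Hence it is torsion-free.
\end{itemize}

\begin{definition}
Let $\br\nmid p$ be a prime of $\kbar$ and $\bq\nmid p$ a prime of $K^{(p)}$. The pair $(\br,\bq)$ is \emph{linked} if $\sigma(D_{\br})\subset D_{\bq}$ and $1\neq\sigma(I_{\br})\subset I_{\bq}$. Its \emph{exponent} is the element $u\in\bZ_p$ such that, modulo inertia, $\sigma$ sends the Frobenius element at $\br$ to the $u$-th power of the Frobenius element at $\bq$.
\end{definition}

Comparing the actions of the two Frobenius elements on $\sigma(I_{\br})$ gives
\begin{equation}\label{norm}
\Nm(\fr)=\Nm(\fq)^u\quad\text{in }\bZ_p^*.
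\end{equation}
The next two lemmas adapt arguments of \cite{Uchida,OpenAI} to pro-$p$ groups.

\begin{lem}\label{link}
Assume that $p$ is odd or $K$ is totally imaginary. If $\br\nmid p$ and $\sigma(I_{\br})\neq1$, then $\br$ belongs to a linked pair.
\end{lem}
\begin{proof}
The restriction of $\sigma$ to $D_{\br}$ factors through $G_{k_\fr}^{(p)}$. This group has nontrivial inertia, so it is $\bZ_p\rtimes\bZ_p$ with faithful action. By (c), its inertia subgroup maps injectively to $G_K^{(p)}$. By faithfulness, so does the whole group. Thus $\sigma(D_{\br})\subset D_{\bq}$ for some $\bq\nmid p$, by (b). The image of $I_{\br}$ in $D_{\bq}/I_{\bq}\simeq\bZ_p$ is killed by $\Nm(\fr)-1$, and hence is trivial.
\end{proof}

\begin{lem}\label{almostall}
Assume that $\mu_{2p}\subset K$ and that $\sigma$ is open. Then almost every prime of $K$ lies below the second member of a linked pair.
\end{lem}
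\begin{proof}
Let $T$ be the set of primes $\fq\nmid p$ for which this fails, and let $a\in K^*$ be a unit outside $T$. By Lemma \ref{link}, the pull-back by $\sigma$ of the mod $p$ Kummer character of $a$ is unramified outside $p$. The group $G_k$ has only finitely many such characters. Since $\sigma$ is open, pull-back of characters has finite kernel. Hence the $T$-units have finite image in $K^*/K^{*p}$, and $T$ is finite.
\end{proof}

\section{Embeddings of algebraic number fields}

In this section, all fields lie in $\Qbar$, and $k,K,L$ are number fields.

\begin{lem}\label{rigid}
Let $g\in G_\bQ$. Assume that $ghg^{-1}$ and $h$ have the same image in $G_L^{\ab}/p$ for all $h$ in some sufficiently small open subgroup of $G_\bQ$. Then $g\in G_L$.
\end{lem}
\begin{proof}
We may take the subgroup to be $G_M$, with $M/\bQ$ Galois and $L\subset M$. Let $\bq$ be a prime of $\Qbar$ above a rational prime which splits completely in $M$. If $g\notin G_L$, then $\bq$ and $g\bq$ restrict to distinct primes of $L$. By the Grunwald--Wang theorem \cite[(9.2.8)]{NSW}, some character $G_L\to\bZ/p\bZ$ is nontrivial on $D_{\bq}$ and trivial on $D_{g\bq}=gD_{\bq}g^{-1}$. As $D_{\bq}\subset G_M$, this contradicts the assumption.
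\end{proof}

\begin{lem}\label{patch}
Let $\Omega/K$ be a $p$-closed Galois extension and $\sigma:G_k\to G(\Omega/K)$ a homomorphism. For a finite Galois subextension $L/K$, write $\sigma_L:\sigma^{-1}(G(\Omega/L))\to G_L^{(p)}$ for the induced homomorphism.
\begin{itemize}
\item[$(i)$] At most one embedding induces $\sigma$.
\item[$(ii)$] An embedding which induces $\sigma$ on an open subgroup of $G_k$ induces $\sigma$.
\item[$(iii)$] If $\sigma_L$ is geometric for all sufficiently large $L$, then $\sigma$ is geometric.
\end{itemize}
\end{lem}
\begin{proof}
$(i)$ Given two such embeddings, we may assume that one is the inclusion. The other is $\gamma|_\Omega$ for some $\gamma\in G_\bQ$. Then $\gamma^{-1}h\gamma$ and $h$ agree on $\Omega$ for all $h\in G_k$. For each number field $L\subset\Omega$ we have $L^{(p)}\subset\Omega$, so $\gamma\in G_L$ by Lemma \ref{rigid}.

$(ii)$ Suppose that $\tau$ induces $\sigma$ on $H$, and let $g\in G_k$. Then $g\tau\sigma(g)^{-1}$ induces $\sigma$ on $gHg^{-1}$. Applying $(i)$ to $H\cap gHg^{-1}$, we see that it equals $\tau$.

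$(iii)$ By $(ii)$, the embedding of $L^{(p)}$ which induces $\sigma_L$ also induces $G_k\to G(L^{(p)}/K)$. By $(i)$, these embeddings are compatible as $L$ grows. Their union induces $\sigma$.
\end{proof}

\begin{prop}\label{criterion}
Let $\sigma:G_k\to G_K^{(p)}$ be a homomorphism and $M_0$ a number field. Assume that, for almost every rational prime $q$ which splits completely in $M_0$, there is a linked pair with both members above $q$. Then $\sigma$ is geometric.
\end{prop}
\begin{proof}
Write $\pi:G_K\to G_K^{(p)}$ for the projection. Let $U$ be an open normal subgroup of $G_K^{(p)}$, with fixed field $L$. Put $A_U=U^{\ab}/p=G_L^{\ab}/p$. Let $X_U$ be the set of $\gamma\in G_\bQ$ such that $\sigma(h)$ and $\pi(\gamma^{-1}h\gamma)$ have the same image in $A_U$ for all $h$ in some sufficiently small open subgroup.

We claim that $X_U$ is closed and nonempty. Choose a finite Galois extension $M/\bQ$ containing $M_0kL$ such that $\sigma(G_M)\subset U$. For $\gamma\in G_\bQ$, the homomorphism
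\[
\delta_\gamma:G_M\longrightarrow A_U,\qquad h\longmapsto\sigma(h)\,\pi(\gamma^{-1}h\gamma)^{-1}
\]
depends only on $\gamma|_M$. We have $\gamma\in X_U$ exactly when $\Ker\delta_\gamma$ is open. Thus $X_U$ is closed.

Suppose that $X_U$ is empty. Then the groups $\Ker\delta_\gamma$ have Haar measure zero, and they have only finitely many $G_\bQ$-conjugates in all. Hence there are $h\in G_M$ and a finite quotient $B$ of $A_U$ such that $\delta_\gamma(\eta h\eta^{-1})$ is nontrivial in $B$ for all $\gamma,\eta\in G_\bQ$. By the Chebotarev density theorem, infinitely many primes $q$ split completely in $M$ and have the following property:
\begin{equation}\label{cheb}
\delta_\gamma(\phi)\neq1\text{ in }B\quad\text{for all }\gamma\text{ and all Frobenius lifts }\phi\in G_\bQ\text{ above }q.
\end{equation}
Choose such a $q$ so that the extension of $L$ defined by $B$ is unramified above $q$, and so that there is a linked pair $(\br,\bq)$ above $q$. Both norms in \eqref{norm} equal $q$, so the exponent is $1$. Let $\phi$ be a Frobenius lift at $\br$, and choose $\gamma$ with $\gamma^{-1}\br$ above $\bq$. Then $\sigma(\phi)\pi(\gamma^{-1}\phi\gamma)^{-1}$ lies in $I_{\bq}\cap U$, whose image in $B$ is trivial. This contradicts \eqref{cheb} and proves the claim.

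For $U'\subset U$ we have $X_{U'}\subset X_U$. By compactness, some $\gamma$ lies in every $X_U$. After re-embedding $K^{(p)}$ in $\Qbar$ by $\gamma$, we may assume $\gamma=1$. Let $g\in G_k$, and lift $\sigma(g)$ to $\tilde g\in G_K$. For $h$ in a small open subgroup, we have in $A_U$
\[
\pi(ghg^{-1})=\sigma(ghg^{-1})=\sigma(g)\sigma(h)\sigma(g)^{-1}=\pi(\tilde gh\tilde g^{-1}).
\]
Conjugating by $\tilde g^{-1}$ and applying Lemma \ref{rigid}, we obtain $\tilde g^{-1}g\in G_L$. This holds for all $U$. Therefore $g|_{K^{(p)}}=\sigma(g)$, and the inclusion induces $\sigma$.
\end{proof}

\section{Frobenius eigenvalues in pro-$p$ towers}

Let $C$ be a smooth proper geometrically connected curve of genus $g\geq3$ over a finite field $\bF_Q$ with $p\nmid Q$. Assume that Frobenius acts unipotently on $H^1(C_{\overline{\bF}_Q},\bF_p)$. Put $\Delta=\pi_1(C_{\overline{\bF}_Q})^{(p)}$ and $\Pi_C=\pi_1(C)^{(p)}$. The outer action of Frobenius on the center-free group $\Delta$ then factors through $\bZ_p$, so we have an exact sequence
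\[
1\longrightarrow\Delta\longrightarrow\Pi_C\longrightarrow\bZ_p\longrightarrow1.
\]
For an open characteristic subgroup $\Delta'\subset\Delta$, the group $\Pi_C$ acts on $V(\Delta')=\Delta'^{\,\ab}\otimes_{\bZ_p}\bQ_p$. As $\Pi_C$ is pro-$p$, all eigenvalues are principal units of $\Qbar_p$. For $\Delta''\subset\Delta'$, the map $V(\Delta'')\to V(\Delta')$ is surjective.

\begin{lem}\label{powers}
If $x,y\in\Pi_C$ have the same image in $\bZ_p$, then $x^{p^n}$ and $y^{p^n}$ act in the same way on $V(\Delta')$ for all large $n$.
\end{lem}
\begin{proof}
The action factors through $\Pi_C/\Delta'$. This group has an open normal subgroup which meets the finite group $\Delta/\Delta'$ trivially. That subgroup injects into $\bZ_p$ and contains all $p^n$-th powers for large $n$.
\end{proof}

The proof of the next proposition combines two standard tools. One is Serre's construction of towers with a split point \cite{Serre2}. The other is the positivity argument for the limiting distribution of Frobenius angles \cite{Serre3,Tsfasman-Vladut}.

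\begin{prop}\label{rank}
Let $\phi\in\Pi_C$ lift the Frobenius element. The eigenvalues of $\phi$ on the spaces $V(\Delta')$ are algebraic over $\bQ$. As $\Delta'$ varies, they generate a multiplicative group of infinite rank.
\end{prop}
\begin{proof}
A power of $\phi$ acts on $V(\Delta')$ as a power of Frobenius on the Tate module of a Jacobian. This gives the first assertion.

For the second, Lemma \ref{powers} allows us to replace $\bF_Q$ by an extension of $p$-power degree, and $\phi$ by any lift of its Frobenius element. We may therefore assume that $\phi$ acts trivially on $\Delta^{\ab}/p$, and that $\phi$ is a Frobenius element at a point $y\in C(\bF_Q)$.

\smallskip
\emph{Step 1: a tower with many points.}
Let $x_1,\dots,x_{2g}$ be standard generators of $\Delta$. The quotient of $\Pi_C$ by the closed normal subgroup generated by $\phi$ is presented on these generators by the surface relation and the $2g$ relations $\phi x_i\phi^{-1}=x_i$, the left sides being written in terms of the $x_j$. All these relations lie in the Frattini subgroup. A nontrivial finite $p$-group of generator rank $d$ needs more than $d^2/4$ relations, by the Golod--Shafarevich theorem \cite[(3.9.7)]{NSW}. Since $2g+1\leq g^2$, the quotient is infinite.

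We obtain geometrically connected \'etale Galois $p$-coverings $C_j\to C$, of degrees $d_j\to\infty$, in which $y$ splits completely. Their genera are $g_j=d_j(g-1)+1$. Their Frobenius eigenvalues occur among the eigenvalues in the statement. Write $m_j(\lambda)$ for the multiplicity of the eigenvalue $\lambda$ for $C_j$. Then
\begin{equation}\label{trace}
\sum_\lambda m_j(\lambda)\lambda=Q+1-\#C_j(\bF_Q)\leq Q+1-d_j.
\end{equation}

\emph{Step 2: along a subsequence, $m_j(\lambda)=o(g_j)$ for every $\lambda$.}
Fix an embedding $\Qbar\subset\bC$. Let $\omega_j$ be the probability measure on the unit circle which gives mass $m_j(\lambda)/2g_j$ to $\lambda/\sqrt Q$. Passing to a subsequence, we may assume that $\omega_j$ converges weakly to a measure $\omega$. Put $c_m=\int z^m\,d\omega$. For $m\geq1$,
\[
c_{-m}=c_m=\lim_j\frac{Q^m+1-\#C_j(\bF_{Q^m})}{2g_jQ^{m/2}}\leq0.
\]
The Fej\'er kernel $\Phi_n(z)=\sum_{|m|<n}(1-|m|/n)z^m$ is nonnegative on the circle, and $\Phi_n(1)=n$. Integrating it gives $\sum_{0<|m|<n}(1-|m|/n)|c_m|\leq1$. Hence, for every $z_0$ on the circle and every $n$,
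\[
n\,\omega(\{z_0\})\leq\int\Phi_n(z/z_0)\,d\omega\leq2.
\]
Thus $\limsup_j\omega_j(\{z_0\})\leq\omega(\{z_0\})=0$.

\smallskip
\emph{Step 3: conclusion.}
Suppose that the rank is finite. Then there is a number field $M\supset\mu_{2p}$ which contains a positive power of every eigenvalue. Let $\lambda\notin M$ be a Frobenius eigenvalue of $C_j$. The characteristic polynomial has rational coefficients, so the conjugates of $\lambda$ over $M$ are eigenvalues of the same multiplicity. They have the form $\zeta\lambda$ with $\zeta$ a root of unity. Since $\zeta$ is a principal unit, its order is a power of $p$.

Hence $c=\lambda^{p^e}\in M$ for some minimal $e\geq1$. Since $\mu_p\subset M$, minimality shows that $c\notin M^{*p}$. Since $\mu_{2p}\subset M$, the polynomial $T^{p^e}-c$ is therefore irreducible over $M$ \cite[VI, Theorem 9.1]{Lang}. Thus the conjugates of $\lambda$ over $M$ have sum zero.

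It follows that only the eigenvalues lying in $M$ contribute to the sum in \eqref{trace}. These are integers of $M$ all of whose conjugates have absolute value $\sqrt Q$, so they belong to a finite set independent of $j$. By Step 2, the sum is $o(g_j)=o(d_j)$. This contradicts \eqref{trace}.
\end{proof}

\section{Recovering the residue characteristics}

In this section, $F$ is a finitely generated field with field of constants $k$, and $K$ is a number field.

\begin{lem}\label{weights}
Let $V$ be a finite-dimensional continuous $\bQ_p$-representation of $G_F$. Assume that there is a $G_F$-equivariant homomorphism $N_F\to V$ whose image spans $V$.
\begin{itemize}
\item[$(i)$] If $G_F$ acts trivially on $V$, then $V=0$.
\item[$(ii)$] Let $\br\nmid p$ be a prime of $\kbar$. Let $g\in G_F$ map to an element of $D_{\br}\subset G_k$ which lifts an integral power of Frobenius. Then the eigenvalues of $g$ on $V$ are algebraic over $\bQ$.
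\end{itemize}
\end{lem}
\begin{proof}
The action on $V$ factors through $G_k$. Choose a smooth projective model $Z$ of $F$ over $k$. Let $V_0\subset V$ be the subrepresentation spanned by the images of the inertia groups of the prime divisors of $Z_{\kbar}$. Finitely many divisors suffice to span it. An open subgroup of $G_k$ fixes each of these divisors, and so acts on $V_0$ by the cyclotomic character.

By purity of the branch locus, $N_F\to V/V_0$ factors through $\pi_1(Z_{\kbar})$. Hence $V/V_0$ is a quotient of the rational Tate module of the Albanese variety of $Z$.

At almost all primes $\fr$, the Frobenius eigenvalues on $V_0$ and $V/V_0$ therefore have absolute values $\Nm(\fr)$ and $\Nm(\fr)^{1/2}$, respectively. This proves $(i)$. At \emph{every} prime $\fr\nmid p$, a lift of an integral power of Frobenius has algebraic eigenvalues on the Tate module of an abelian variety \cite[IX, \S4]{SGA7}. This proves $(ii)$.
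\end{proof}

\begin{prop}\label{constants}
Let $\Omega/K$ be a $p$-closed Galois extension containing $\mu_p$. Then every open homomorphism $\sigma:G_F\to G(\Omega/K)$ is constant.
\end{prop}
\begin{proof}
Enlarging $K$, we may assume that $\sigma$ is surjective. Let $L/K$ be a finite Galois subextension containing $\mu_{2p}$. Let $\Gamma_L$ be the Galois group of the composite of all $\bZ_p$-extensions of $L$, and put $V_L=\Gamma_L\otimes_{\bZ_p}\bQ_p$.

The group $G(L/K)$ acts faithfully on $V_L$. Indeed, by class field theory, $V_L$ is the cokernel of the logarithm $\mathcal O_L^*\otimes\bQ_p\to L\otimes\bQ_p$. Over $\bC$, the target becomes the permutation representation on the embeddings $\iota:L\to\bC$. By Dirichlet's theorem, the source is isomorphic to a subrepresentation of the span of the vectors $\iota+\bar\iota$. Thus, after extension of scalars, $V_L$ contains a copy of the span of the vectors $\iota-\bar\iota$. This span is faithful because $L$ is totally imaginary.

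Write $\sigma^{-1}(G(\Omega/L))=G_{F'}$. By Lemma \ref{weights}~$(i)$, the map $G_{F'}\to V_L$ kills $N_{F'}$. For $n\in N_F$ and $h\in G_{F'}$, the commutator $nhn^{-1}h^{-1}$ lies in $N_{F'}$. Hence $\sigma(n)$ acts trivially on $V_L$, and so fixes $L$. As $L$ is arbitrary, $\sigma(n)=1$.
\end{proof}

\begin{definition}\label{adapted}
Let $Y$ be a hyperbolic curve over $K$. A Galois extension $\Omega/K$ is \emph{adapted to $Y$} if $\Omega$ is $p$-closed, $\mu_p\subset\Omega$, and $G_\Omega$ acts trivially on $H^1(Y_{\overline K},\bF_p)$. In this case we put
\[
\Delta_Y=\pi_1(Y_{\overline K})^{(p)},\qquad
\Pi_Y^\Omega=\pi_1(Y)/\Ker\bigl(\pi_1(Y_\Omega)\to\pi_1(Y_\Omega)^{(p)}\bigr).
\]
\end{definition}

The kernel of $\Out(\Delta_Y)\to\Aut(\Delta_Y^{\ab}/p)$ is pro-$p$, so the outer action of $G_\Omega$ on $\Delta_Y$ is trivial. Since $\Delta_Y$ is center-free, the geometrically pro-$p$ fundamental group of $Y_\Omega$ is $\Delta_Y\times G_\Omega$. We deduce an exact sequence
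\begin{equation}\label{exact}
1\longrightarrow\Delta_Y\longrightarrow\Pi_Y^\Omega\longrightarrow G(\Omega/K)\longrightarrow1.
\end{equation}
By Proposition \ref{constants}, an open homomorphism $\sigma:G_F\to\Pi_Y^\Omega$ maps $N_F$ into $\Delta_Y$. It therefore induces an open homomorphism $\sigma_0:G_k\to G(\Omega/K)$.

We shall use the $p$-adic six exponentials theorem \cite{Serre}:
\begin{quote}
Let $x_1,x_2\in\bC_p$ be linearly independent over $\bQ$, and likewise $y_1,y_2,y_3\in\bC_p$. If the six series $\exp(x_iy_j)$ converge, then at least one of their values is transcendental.
\end{quote}

\begin{prop}\label{base}
Let $\Omega/K$ be adapted to $Y$. Let $\sigma:G_F\to\Pi_Y^\Omega$ be an open homomorphism such that $\sigma(N_F)$ is open in $\Delta_Y$. Then $\sigma_0$ is geometric.
\end{prop}
\begin{proof}
By Lemma \ref{patch}~$(ii)$, we may replace $F$ by a finite extension whenever convenient. For every sufficiently large finite Galois subextension $L$ of $\Omega/K$, the extension $L^{(p)}/L$ is adapted to $Y_L$. By Lemma \ref{patch}~$(iii)$, we may thus assume that $\mu_{2p}\subset K$ and $\Omega=K^{(p)}$. Then $\Pi_Y^\Omega=\pi_1(Y)^{(p)}$.

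Some open subgroup of this group corresponds to a covering of $Y$ whose smooth compactification has genus at least $3$. We pass to this subgroup, and then to its quotient given by the compactification. This replaces $K$ by a finite extension inside $K^{(p)}$ and preserves all the hypotheses. So we may assume that $Y$ is proper of genus at least $3$. Write $\Pi=\pi_1(Y)^{(p)}$ and $\Delta=\Delta_Y$.

Let $(\br,\bq)$ be a linked pair for $\sigma_0$, with exponent $u$, such that $Y$ has good reduction $C$ at $\fq$. We claim that $u\in\bQ$.

The inverse image $\Pi_{\bq}\subset\Pi$ of $D_{\bq}$ is $\pi_1(Y_{K_\fq})^{(p)}$. Specialization gives a surjection $\Pi_{\bq}\to\Pi_C$. It is an isomorphism on $\Delta$, and it lies over $D_{\bq}\to D_{\bq}/I_{\bq}=\bZ_p$. In particular, $C$ satisfies the assumptions of \S3. Let $\phi\in\Pi_C$ lift Frobenius. By Proposition \ref{rank}, there is an open characteristic subgroup $\Delta'\subset\Delta$ such that $\phi$ has three multiplicatively independent algebraic eigenvalues $\lambda_1,\lambda_2,\lambda_3$ on $V=V(\Delta')$. Shrinking $\Delta'$, we may assume $\Delta'\subset\sigma(N_F)$.

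Choose an open subgroup $\Pi'\subset\Pi$ with $\Pi'\cap\Delta=\Delta'$, and write $\sigma^{-1}(\Pi')=G_{F'}$. Then $\sigma(N_{F'})=\Delta'$. Hence Lemma \ref{weights} applies to $V$ as a representation of $G_{F'}$. Let $g\in G_F$ map to a Frobenius lift at $\br$. A positive power of $g$ lies in $G_{F'}$, so the eigenvalues of $\sigma(g)$ on $V$ are algebraic.

On the other hand, $\sigma(g)$ lies in $\Pi_{\bq}$ and has image $u$ in $\bZ_p$. By Lemma \ref{powers}, $\sigma(g)^{p^n}$ acts on $V$ as $\phi^{up^n}$ for large $n$. Put $y_j=p^n\log\lambda_j$. These three numbers are linearly independent over $\bQ$. For large $n$, the six numbers
\[
\exp(y_j)=\lambda_j^{p^n},\qquad\exp(uy_j)=\lambda_j^{up^n}\qquad(j=1,2,3)
\]
are defined and algebraic. By the six exponentials theorem, $u\in\bQ$.

Write $u=a/b$ with integers $a$ and $b>0$. By \eqref{norm}, the rational numbers $\Nm(\fr)^b$ and $\Nm(\fq)^a$ are equal. So $\fr$ and $\fq$ have the same residue characteristic. By Lemma \ref{almostall}, there is such a pair above almost every rational prime. Proposition \ref{criterion} now shows that $\sigma_0$ is geometric.
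\end{proof}

\section{Embeddings of function fields}

In this section, $L$ is a finitely generated field, and $\nu\neq1$ is an automorphism of $L$ which fixes the field of constants pointwise. For $f\in L^*$, put $\partial f=\nu(f)/f$.

\begin{definition}
An element $t\in L\setminus\{0,1\}$ is \emph{good} if $\partial t$ and $\partial(1-t)$ are linearly independent in the $\bF_p$-vector space $L^*/L^{*p}$.
\end{definition}

Good elements are moved by $\nu$, and hence are transcendental over $\bQ$.

\begin{lem}\label{good}
Let $S\subset L$ be finite. There are infinitely many $x\in L\setminus S$ such that $(x-a)/(b-a)$ is good for all distinct $a,b\in S$.
\end{lem}
\begin{proof}
Choose $y\in L$ with $\nu(y)\neq y$, and a normal projective model of $L$. For $n\in\bZ$, let $w_n$ be the valuation of a prime divisor along which $y-n$ vanishes. The $w_n$ are distinct. A given element of $L^*$ is a unit for almost all $w_n$, and hence also for almost all $w_n\circ\nu$. Applying this to $\nu(y)-y$, we find that $w_n(\nu(y-n))=0$ for almost all $n$. For these $n$ we have $w_n\circ\nu\neq w_n$.

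Write $S=\{a_1,\dots,a_m\}$. By the above, we can choose $v_1,\dots,v_m$ among the $w_n$ such that the $2m$ valuations $v_i$, $v_i\circ\nu$ are distinct and vanish on all the differences $a_j-a_l$ with $j\neq l$. By weak approximation, infinitely many $x$ satisfy
\[
v_i(x-a_i)=1,\qquad(v_i\circ\nu)(x-a_1)=-p\qquad(1\leq i\leq m).
\]
For $t=(x-a_j)/(a_l-a_j)$, we then have $v_i(\partial t)\equiv-\delta_{ij}$ and $v_i(\partial(1-t))\equiv-\delta_{il}$ modulo $p$. Thus $t$ is good.
\end{proof}

Let $M$ be a field of characteristic zero and $W\subset M^*$ a finite subgroup. We note that, for $z\in M$ transcendental over $\bQ$,
\begin{equation}\label{lift}
z'\in zW\ \text{ and }\ 1-z'\in(1-z)W\quad\Longrightarrow\quad z'=z.
\end{equation}
Indeed, an equation $1-\zeta z=\zeta'(1-z)$ with $\zeta,\zeta'\in W$ forces $\zeta=\zeta'=1$.

\begin{prop}\label{additive}
Let $A$ be an abelian group containing $M^*/W$. Let $\theta:L^*\to A$ be a homomorphism with finite kernel such that $\theta(-1)=-W$. Assume that, for each good $t$, there is a transcendental element $t^\sharp\in M$ with
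\[
\theta(t)=t^\sharp W,\qquad\theta(1-t)=(1-t^\sharp)W.
\]
Then there is a unique field embedding $\tau:L\to M$ such that $\theta(a)=\tau(a)W$ for all $a\in L^*$.
\end{prop}
\begin{proof}
Let $a\in L^*$. By Lemma \ref{good}, there is an $x$ such that $x$ and $x/a$ are good. Hence $\theta(a)\in M^*/W$. We regard $\theta(a)$ as a finite subset of $M^*$.

For $\{0,1\}\subset S\subset L$, call a map $\tau:S\to M$ \emph{admissible} if $\tau(0)=0$, $\tau(1)=1$, and
\[
\tau(b)-\tau(a)\in\theta(b-a)\quad\text{for all distinct }a,b\in S.
\]

We first construct an admissible map when $S$ is finite. Take $x$ as in Lemma \ref{good}; in particular, $x$ is good. For distinct $a,b\in S$, put $t=(x-a)/(b-a)$. For $c\in\theta(b-a)$, we have $ct^\sharp\in\theta(x-a)$ and $c(t^\sharp-1)\in\theta(x-b)$. Letting $c$ vary, we see that
\begin{equation}\label{triangle}
\text{for each }P\in\theta(x-a)\text{ there is }P'\in\theta(x-b)\text{ with }P-P'\in\theta(b-a).
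\end{equation}
Apply this with $a=0$ and $P=x^\sharp$. For each $b\neq0$ in $S$, we obtain $\tau(b)\in\theta(b)$ with $x^\sharp-\tau(b)\in\theta(x-b)$. We may take $\tau(1)=1$, and we put $\tau(0)=0$.

Now apply \eqref{triangle} to arbitrary $a\neq b$, with $P=x^\sharp-\tau(a)$. For some $\zeta\in W$,
\[
(x^\sharp-\tau(a))-\zeta(x^\sharp-\tau(b))\in\theta(b-a).
\]
There are only finitely many possibilities for $\tau(a)$, $\tau(b)$ and $\zeta$. So if $\zeta\neq1$, then $x^\sharp$ lies in a finite set which does not depend on $x$. Since $\Ker\theta$ is finite, this happens for only finitely many $x$. For any other choice of $x$, the map $\tau$ is admissible.

The admissible maps on a finite set $S$ thus form a nonempty finite set. Passing to the inverse limit, we obtain an admissible map $\tau:L\to M$. It is the only one. Indeed, if $x$ and $x/a$ are good, then \eqref{lift} gives $\tau(x)=x^\sharp$ and $\tau(x)/\tau(a)=(x/a)^\sharp$, which determines $\tau(a)$.

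For $c\in L^*$, the maps $a\mapsto\tau(ca)/\tau(c)$ and $a\mapsto1-\tau(1-a)$ are admissible, so both equal $\tau$. Thus the injective map $\tau$ is multiplicative and satisfies $\tau(1-a)=1-\tau(a)$. It follows that $\tau(-1)=-1$ and $\tau(c-a)=\tau(c)-\tau(a)$. Hence $\tau$ is a field embedding. Any embedding as in the statement is admissible, and so equals $\tau$.
\end{proof}

\section{The main results}

Let $k$ be a number field. Let $X$ be a smooth geometrically connected $k$-variety, or the spectrum of the function field of such a variety. We use the following case of Mochizuki's theorem \cite[Theorem 16.5]{Mochizuki}.
\begin{quote}
Let $Y$ be a hyperbolic curve over $k$. The dominant $k$-morphisms $X\to Y$ correspond bijectively to the open homomorphisms $\pi_1(X)\to\Pi_Y^{\kbar}$ over $G_k$, taken up to conjugation by $\Delta_Y$.
\end{quote}
Here $\Pi_Y^{\kbar}$ is the geometrically pro-$p$ fundamental group of $Y$.

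If $F$ is the function field of $X$, then $G_F\to\pi_1(X)$ and $N_F\to\pi_1(X_{\kbar})$ are surjective. So the results of \S4 apply to homomorphisms defined on $\pi_1(X)$.

\begin{prop}\label{morphism}
Let $Y$ be a hyperbolic curve over a number field $K$, and let $\Omega/K$ be adapted to $Y$. Let $\sigma:\pi_1(X)\to\Pi_Y^\Omega$ be an open homomorphism which maps $\pi_1(X_{\kbar})$ onto an open subgroup of $\Delta_Y$. Then $\sigma_0$ is induced by a unique embedding $\tau_0:\Omega\to\kbar$. If we regard $\Omega$ as a subfield of $\kbar$ via $\tau_0$, then $\sigma$ is induced, up to conjugation by $\Delta_Y$, by a unique dominant $K$-morphism $X\to Y$.
\end{prop}
\begin{proof}
The first assertion follows from Proposition \ref{base} and Lemma \ref{patch}~$(i)$. After the identification, $K\subset k$ and $\sigma_0$ is the restriction map. By \eqref{exact},
\[
\Pi_{Y_k}^{\kbar}=\Pi_Y^\Omega\times_{G(\Omega/K)}G_k.
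\]
Thus giving $\sigma$ amounts to giving a homomorphism $\pi_1(X)\to\Pi_{Y_k}^{\kbar}$ over $G_k$. This homomorphism is open, by the hypothesis on $\pi_1(X_{\kbar})$. Now apply Mochizuki's theorem.
\end{proof}

\begin{theorem}\label{curves}
Let $Y$ and $\Omega$ be as above, and assume that $X$ is a variety. Then the dominant morphisms of schemes $X\to Y$ correspond bijectively to the conjugacy classes of open homomorphisms $\pi_1(X)\to\Pi_Y^\Omega$ which do not factor through $G_k$.
\end{theorem}
\begin{proof}
A dominant morphism maps $K$ into $k$. It induces open homomorphisms on both the arithmetic and the geometric fundamental groups, and so gives a class of the stated kind.

Conversely, let $\sigma$ represent such a class. By Proposition \ref{constants}, $\sigma(\pi_1(X_{\kbar}))$ lies in $\Delta_Y$. It is nontrivial, topologically finitely generated, and normal in an open subgroup of $\Delta_Y$. Such a subgroup of a pro-$p$ surface group is open \cite[Theorem 1.5]{Mochizuki-Tamagawa}. By Proposition \ref{morphism}, $\sigma$ comes from a dominant morphism.

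Finally, suppose that $f$ and $f'$ give the same class. For suitable choices of \'etale paths, they give the same homomorphism $\sigma$. These choices also provide embeddings $\Omega\to\kbar$ which extend $f^*|_K$ and $f'^*|_K$, and both embeddings induce $\sigma_0$. The two uniqueness assertions in Proposition \ref{morphism} give $f=f'$.
\end{proof}

\begin{theorem}\label{main}
Let $F,E$ be finitely generated fields, and $\Omega/E$ a $p$-closed Galois extension containing $\mu_p$. Then every nonconstant open homomorphism $\sigma:G_F\to G(\Omega/E)$ is induced by a unique embedding $\Omega\to\overline F$.
\end{theorem}
\begin{proof}
Enlarging $E$, we may assume that $\sigma$ is surjective. Let $k,K$ be the fields of constants of $F,E$, and put $\Omega_0=\Omega\cap\Qbar$. By Proposition \ref{constants}, $\sigma$ induces a homomorphism $\sigma_0:G_k\to G(\Omega_0/K)$. Choose $n\in N_F$ with $\nu=\sigma(n)\neq1$. Then $\nu$ fixes $\Omega_0$ pointwise.

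Let $L$ run through the finite Galois subextensions of $\Omega/E$ such that $\mu_p\subset L$ and $\nu|_L\neq1$. Their union is $\Omega$. Write $\sigma^{-1}(G(\Omega/L))=G_{F_L}$, and let $K_L$ be the field of constants of $L$. Good elements of $L$ are understood with respect to $\nu|_L$.

\smallskip
\emph{Step 1: good elements give surjections.}
Let $Y=\bP^1_{K_L}\setminus\{0,1,\infty\}$, with coordinate $T$. The extension $\Omega_0/K_L$ is adapted to $Y$. A good element $t\in L$ defines a point of $Y(L)$, and hence a homomorphism $G_L\to\Pi_Y^{\Omega_0}$. This maps $G_\Omega$ into the pro-$p$ group $\Delta_Y$, and therefore kills $G_\Omega$. Composing with $\sigma$, we obtain
\[
\sigma_t:G_{F_L}\longrightarrow G(\Omega/L)\longrightarrow\Pi_Y^{\Omega_0},
\]
which maps $N_{F_L}$ into $\Delta_Y$. We claim that $\sigma_t(N_{F_L})=\Delta_Y$.

The mod $p$ Kummer characters of $T$ and $1-T$ form a basis of $H^1(\Delta_Y,\mu_p)$. So if the claim fails, there is an element $f=t^i(1-t)^j$, with $(i,j)\not\equiv(0,0)$ modulo $p$, whose Kummer character $\chi_f:G(\Omega/L)\to\mu_p$ kills $\sigma(N_{F_L})$. For $h\in G_{F_L}$, we have $n^{-1}hnh^{-1}\in N_{F_L}$. Hence $\chi_f(\nu^{-1}g\nu)=\chi_f(g)$ for all $g\in G(\Omega/L)$. Since $\nu$ fixes $\mu_p$, the left side equals $\chi_{\nu(f)}(g)$. Thus $\partial f\in L^{*p}$, which is impossible because $t$ is good. This proves the claim. By \eqref{exact}, $\sigma_t$ is surjective.

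\smallskip
\emph{Step 2: Kummer classes.}
Good elements exist by Lemma \ref{good}. By Step 1, Proposition \ref{base} and Lemma \ref{patch}, the homomorphism $\sigma_0$ is induced by a unique embedding $\tau_0:\Omega_0\to\kbar$. We use $\tau_0$ to regard $\Omega_0$ as a subfield of $\kbar$. In particular, this identifies the modules $\bZ_p(1)$ on the two sides. Consider the composite
\[
\theta_L:L^*\longrightarrow H^1(G(\Omega/L),\bZ_p(1))\overset{\sigma^*}{\longrightarrow}H^1(G_{F_L},\bZ_p(1)),
\]
where the first arrow is the Kummer map. For a finitely generated field, the kernel of the Kummer map is the finite group of its roots of unity of order prime to $p$. Write $W_L$ for this group in $F_L$, so that the target of $\theta_L$ contains $F_L^*/W_L$. Since $\sigma^*$ is injective, $\Ker\theta_L$ is finite. For $c\in K_L^*$, we have $\theta_L(c)=cW_L$.

Let $t$ be good. By Proposition \ref{morphism}, $\sigma_t$ is induced, up to conjugation by $\Delta_Y$, by a dominant $K_L$-morphism $\Spec F_L\to Y$. This morphism sends $T$ to a transcendental element $t^\sharp\in F_L$. The kernel of $\pi_1(Y)\to\Pi_Y^{\Omega_0}$ has no nontrivial pro-$p$ quotient, so the Kummer classes of $T$ and $1-T$ lie in $H^1(\Pi_Y^{\Omega_0},\bZ_p(1))$. Pulling them back by $\sigma_t$ gives
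\[
\theta_L(t)=t^\sharp W_L,\qquad\theta_L(1-t)=(1-t^\sharp)W_L.
\]
By Proposition \ref{additive}, there is a unique embedding $\tau_L:L\to F_L$ which lifts $\theta_L$.

\smallskip
\emph{Step 3: passage to the limit.}
For $g\in G_F$ and $a\in L^*$, functoriality gives $\theta_L(\sigma(g)a)=g\theta_L(a)$. Hence $g\tau_L\sigma(g)^{-1}$ also lifts $\theta_L$, and so equals $\tau_L$.

Let $L\subset L'$. The embeddings $\tau_L$ and $\tau_{L'}|_L$ agree on $L^*$ modulo $W_{L'}$. By \eqref{lift}, they agree on all transcendental elements, and these generate $L$. Thus the $\tau_L$ glue to an embedding of $\Omega$ which induces $\sigma$.

Any embedding which induces $\sigma$ restricts to $\tau_0$ on $\Omega_0$. It therefore lifts each $\theta_L$, and so restricts to each $\tau_L$. This proves uniqueness.
\end{proof}

\begin{cor}\label{isom}
For $i=1,2$, let $F_i$ be a finitely generated field and $\Omega_i/F_i$ a $p_i$-closed Galois extension containing $\mu_{p_i}$. Assume that $F_1,F_2$ are not both number fields. Then every isomorphism $\sigma:G(\Omega_1/F_1)\to G(\Omega_2/F_2)$ is induced by a unique element of $\Iso(\Omega_2/F_2,\Omega_1/F_1)$.
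\end{cor}
\begin{proof}
By symmetry, we may assume that $F_1$ is not a number field. Choose $f\in F_1$ with a simple zero along a prime divisor of a model. A $p_1$-th root of $f$ lies in $\Omega_1$ but not in $F_1\Qbar$. Hence $N_{F_1}$ has nontrivial image in $G(\Omega_1/F_1)$, and $\sigma$ is nonconstant as a homomorphism on $G_{F_1}$. By Proposition \ref{constants}, $F_2$ is not a number field either.

Theorem \ref{main} thus applies to $\sigma$ and $\sigma^{-1}$. It gives embeddings $\Omega_2\to\Omega_1$ and $\Omega_1\to\Omega_2$ which respect the base fields. Their composites induce the identity maps. By uniqueness, the two embeddings are mutually inverse.
\end{proof}

\begin{cor}\label{outer}
Let $\cC$ be a full class containing $\bZ/2\bZ$, and let $F_1,F_2$ be as in Corollary \ref{isom}. Then $\Iso(F_2,F_1)\to\OutIso(G_{F_1}^\cC,G_{F_2}^\cC)$ is bijective.
\end{cor}
\begin{proof}
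The fields $F_i^\cC$ are $2$-closed. Every isomorphism $F_2\to F_1$ extends to $F_2^\cC\to F_1^\cC$, and the extensions form one orbit under $G_{F_2}^\cC$. Under the bijection of Corollary \ref{isom}, these orbits correspond to the conjugacy classes of isomorphisms.
\end{proof}

We finally return to number fields.

\begin{theorem}\label{relative}
Let $k,K$ be number fields and $\Omega/K$ a $p$-closed Galois extension. Let $\sigma:G_k\to G(\Omega/K)$ be a homomorphism which commutes with the restriction maps to $G_\bQ^{\ab}/p$. Then $\sigma$ is induced by a unique embedding $\Omega\to\kbar$.
\end{theorem}
\begin{proof}
By Lemma \ref{patch}, we may assume that $\Omega=K^{(p)}$, and that $\sqrt{-1}\in K$ if $p=2$. Let $q\neq p$ split completely in $k(\mu_p)$, and let $\psi$ be a character of $G(\bQ(\mu_q)/\bQ)$ of order $p$. For $\br$ above $q$, the hypothesis gives $\psi(\sigma(I_{\br}))=\psi(I_{\br})\neq1$. By Lemma \ref{link}, $\br$ belongs to a linked pair $(\br,\bq)$. Then $\psi(I_{\bq})\neq1$, so $\bq$ lies above $q$. Now apply Proposition \ref{criterion}.
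\end{proof}

\begin{rem}\label{limits}
$(i)$ Theorem \ref{curves} fails if constant homomorphisms are allowed. Take $p=2$, $\Omega=\bQ^{(2)}$ and $Y=\bP^1_\bQ\setminus\{0,1,\infty\}$. Let $k$ be a cubic field. By approximation at the primes above a completely split rational prime, choose $y\in k$ such that $y$ and $1-y$ are independent in $k^*/\bQ^*k^{*2}$. The point $y$ gives a homomorphism $G_k\to\pi_1(Y)^{(2)}$ which is injective on $H^1(-,\bF_2)$, and hence is surjective. But there is no dominant morphism $\Spec k\to Y$.

$(ii)$ Theorem \ref{main} reduces the description of all open homomorphisms $G_F\to G(\Omega/E)$ to the case where $F$ is a number field. If $E$ is also a number field, what remains is the pro-$p$ form of Uchida's conjecture. If $E$ is not a number field, we expect that no such homomorphism exists. Neither statement is proved here.
\end{rem}

\end{document}
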